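\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Remark}[Lemma]{Remark}
\newenvironment{Proof}{\begin{trivlist}\item[]{\bf Proof. }}{\hfill$\Box$\end{trivlist}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\nA}{\nabla_{\!A}}
\newcommand{\db}{\bar\partial_A}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

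\begin{center}
{\LARGE Nonlinear stability of small Abrikosov lattices\\[1ex]
for the magnetic Schr\"odinger equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent The cubic Schr\"odinger equation in the plane with a uniform magnetic field has a branch of small standing waves whose vortices form a hexagonal lattice. We prove that these Abrikosov lattices are nonlinearly stable under localized perturbations, with no symmetry or periodicity imposed on the perturbation. For all times the solution stays locally close to a magnetic translate of the lattice, and the local errors are square integrable over the plane. We obtain the same result for the lowest Landau level equation. The proof combines the energy method with a Bloch-wave analysis of the Hessian. The Hessian has no spectral gap and degenerates to fourth order at long wavelengths, which we overcome by writing the energy in coordinates that follow the deformed lattice.
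\end{abstract}

\section{Introduction}\label{s:1}

We study the defocusing Schr\"odinger equation in a uniform magnetic field,
\begin{equation}\label{e:gp}
 i\psi_t+\nA^2\psi-|\psi|^2\psi=0,\qquad \nA=\nabla-iA,\quad A(x)=\pi x^\perp,
\end{equation}
where $x\in\R^2$, $t\in\R$, $\psi(x,t)\in\mathbb C$, and $x^\perp=(-x_2,x_1)$. We write $x\wedge y=x^\perp\cdot y$. The field has been scaled to $\curl A=2\pi$. Equation \eqref{e:gp} is the Gross--Pitaevskii equation for a rotating condensate in which the centrifugal force balances the trap. Its natural function spaces are $H^s_A$, $s=0,1,2$, defined like the usual Sobolev spaces with $\nA$ in place of $\nabla$.

Two continuous symmetries will be used throughout:
\begin{itemize}
\item {\it phase rotations:} $\psi\mapsto e^{i\theta}\psi$, $\theta\in\R$;
\item {\it magnetic translations:} $(T_h\psi)(x)=e^{i\pi h\wedge x}\psi(x-h)$, $h\in\R^2$.
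\end{itemize}
Both commute with $\nA$, and $T_hT_k=e^{i\pi h\wedge k}T_{h+k}$. Thus the Heisenberg group $G=\{(\theta,h)\}$ acts on solutions by $e^{i\theta}T_h$.

Let $\Lambda$ be the hexagonal lattice whose cells have area one. From the lowest eigenvalue $2\pi$ of $-\nA^2$ there bifurcate standing waves $e^{-i\mu t}\Phi$, where
\[
 \Phi=\epsilon\,(u+O(\epsilon^2)),\qquad \mu=2\pi+O(\epsilon^2),
\]
$|\Phi|$ is $\Lambda$-periodic, and $u$ is a theta function with one zero per cell. These are the {\it Abrikosov lattices} \cite{Ab}. The profile $u$ is itself a standing wave of the {\it lowest Landau level equation}
\begin{equation}\label{e:lll}
 i\psi_t=\Pi(|\psi|^2\psi),\qquad \Pi\psi=\psi,
\end{equation}
where $\Pi$ projects onto $\ker(-\nA^2-2\pi)$. This is the small amplitude limit of \eqref{e:gp}, see \cite{ABN,GGT}.

In the small amplitude limit, the hexagonal lattice is known to minimize the energy among lattices with one vortex per cell \cite{KRA,NV,ABN}. Its linear stability has been studied in physics since the work of Tkachenko \cite{Tk} and Eilenberger \cite{Ei}, see also \cite{SHM}. For the Ginzburg--Landau equations, Sigal and Tzaneteas treated perturbations with the periodicity of the lattice in \cite{ST1}. In \cite{ST2} they reduced stability under finite energy perturbations to the sign of a combination of theta series, which they evaluated numerically. Their nonlinear result concerns a dissipative flow and requires a parity condition on the perturbation. For the Hamiltonian equation \eqref{e:lll}, the closest work is that of Germain, Schwinte and Thomann \cite{GST}. For perturbations which are periodic in one direction, they prove linear stability of the hexagonal lattice and linear instability of rectangular ones. To our knowledge, nonlinear stability under localized perturbations has remained open for both \eqref{e:gp} and \eqref{e:lll}.

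The difficulty is that the lattice is very soft. A slowly varying phase $\varphi$, accompanied by a displacement of the vortices proportional to $\nabla^\perp\varphi$, costs only an energy of order $\int|\nabla^2\varphi|^2$. The energy therefore controls neither the phase nor the positions of the vortices, and the cubic terms in its expansion at $\Phi$ are not dominated by the quadratic ones. Accordingly, we measure the distance to the orbit locally. With $\Sigma=\{e^{i\theta}T_h\Phi\}$, we set
\begin{equation}\label{e:N}
 N(\psi)=\Big(\int_{\R^2}\ \inf_{p\in\Sigma}\|\psi-p\|^2_{H^1_A(B(x,1))}\,dx\Big)^{1/2}.
\end{equation}

\begin{Theorem}\label{t:1} {\rm (Gross--Pitaevskii equation)}\\
There is $\epsilon_0>0$ such that, for each $\epsilon\in(0,\epsilon_0)$, one can find $C_0,\delta_0>0$ with the following property. If $v_0\in H^2_A$ and $\|v_0\|_{H^1_A}\le\delta_0$, then the solution of \eqref{e:gp} with $\psi(0)=\Phi+v_0$ is global and
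\begin{equation}\label{e:main}
 N(\psi(t))\le C_0\|v_0\|_{H^1_A}\qquad\hbox{for all }t\in\R .
\end{equation}
\end{Theorem}

\noindent{\bf Remarks}\\
{\bf 1.} Estimate \eqref{e:main} implies that, on every disc of radius $1/2$ and at every time, $\psi(t)$ is $O(\|v_0\|_{H^1_A})$-close to an exact lattice. Globally, Lemma~\ref{l:mod} gives a diffeomorphism $X$ of $\R^2$ and a phase $\vartheta$, both depending on $t$, such that $\psi\circ X=e^{i\vartheta}(\Phi+w)$ and
\[
 \|\nabla X-I\|_{L^2\cap L^\infty}+\|w\|_{H^1_A}\le C\|v_0\|_{H^1_A}.
\]
{\bf 2.} The proof shows that $\Phi$ is a local minimizer of the energy (Proposition~\ref{p:coer}). We make no claim about global minimality or about decay in time, and our constants depend on $\epsilon$.\\[1mm]
{\bf 3.} The shape of the lattice matters. The small square lattices are spectrally unstable (Remark~\ref{r:sq}).

\medskip
Our second result concerns the limiting equation. Here $N$ is defined by \eqref{e:N} with $u$ in place of $\Phi$.

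\begin{Theorem}\label{t:2} {\rm (Lowest Landau level equation)}\\
There are $C_0,\delta_0>0$ such that, if $v_0\in\Pi L^2(\R^2)$ and $\|v_0\|_{L^2}\le\delta_0$, the solution of \eqref{e:lll} with $\psi(0)=u+v_0$ is global and satisfies $N(\psi(t))\le C_0\|v_0\|_{L^2}$ for all $t\in\R$.
\end{Theorem}

The method starts from the work of Gallay and Haragus \cite{GH} on small periodic waves of the one-dimensional Schr\"odinger equation. They use a conserved energy which is coercive transversally to the group orbit. They also treat the Bloch operators as perturbations of those at zero amplitude, and reduce the critical part of the spectrum to a small matrix whose behavior at long wavelengths is dictated by the symmetries. In their problem the energy method is confined to co-periodic perturbations, because the Hessian has negative Bloch spectrum. We apply their reduction to the Hessian itself, find that it is nonnegative, and feed the result back into the energy method.

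Local orbital stability for localized perturbations goes back to Zhidkov \cite{Zh}. It was recently obtained for Klein--Gordon plane waves in \cite{BGR} and for periodic KdV waves in \cite{BR}. The use of a modulated space variable is borrowed from the theory of dissipative wave trains \cite{JNRZ} and from the elasticity of crystals \cite{EM}. The new points here are the treatment of the noncommutative group $G$, which couples phase and displacement through a nonlinear constraint, and a short proof of the required inequality between theta series.

Section~\ref{s:2} constructs the lattices. Section~\ref{s:3} reduces Theorem~\ref{t:1} to a lower bound on the Hessian, which is proved in Section~\ref{s:4}. Section~\ref{s:5} contains the proof of Theorem~\ref{t:2}, and the Appendix that of the theta inequality.

\section{Small lattice solutions}\label{s:2}

Put $\chi(\ell)=1$ for $\ell\in2\Lambda$ and $\chi(\ell)=-1$ for the other $\ell\in\Lambda$. Since $\ell\wedge\ell'\in\mathbb Z$, the operators $\chi(\ell)T_\ell$ form a representation of $\Lambda$. We introduce the Bloch spaces
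\[
 \BB_k=\{v\in L^2_{\rm loc}\ |\ \chi(\ell)T_\ell v=e^{2\pi i\,\ell\wedge k}v\ \hbox{ for all }\ell\in\Lambda\},\qquad k\in\R^2,
\]
with the norm $\langle|v|^2\rangle^{1/2}$, where $\langle\cdot\rangle$ is the mean over a cell. If $e_k(x)=e^{2\pi i\,k\wedge x}$, then $\BB_k=T_k\BB_0=e_k\BB_0$.

On $\BB_k$ the spectrum of $-\nA^2$ consists of the simple eigenvalues $2\pi,6\pi,\dots$. We let $u$ be a normalized ground state in $\BB_0$ and put $u_k=T_ku$. We have $e_p=T_p\exp(p\cdot\nA)$, and the last factor is a displacement operator of the harmonic oscillator $-\nA^2$. This gives the standard identity $\Pi e_p\Pi=e^{-\pi|p|^2/2}T_p\Pi$, from which we read off the Fourier expansion
\begin{equation}\label{e:fourier}
 \bar u\,u_k=\sum_{\ell\in\Lambda}\chi(\ell)\,e^{-i\pi\ell\wedge k}\,e^{-\pi|k+\ell|^2/2}\,e_{k+\ell}.
\end{equation}
By Parseval's identity,
\begin{equation}\label{e:ab}
\begin{aligned}
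 \alpha(k)&:=\langle|u|^2|u_k|^2\rangle=\sum_{\ell\in\Lambda} e^{-\pi|k+\ell|^2},\\
 \beta(k)&:=\langle\bar u^2u_ku_{-k}\rangle=\sum_{\ell\in\Lambda} e^{-\pi|k+\ell|^2}e^{-2\pi i\,\ell\wedge k}.
\end{aligned}
\end{equation}
Both functions are even, and we write $\alpha_0=\alpha(0)=\beta(0)$.

The lattices are obtained by a classical bifurcation argument, cf.\ \cite{Od}. We seek $\Phi=\epsilon\phi$, with $\phi\in\BB_0$ and $\langle\bar u\phi\rangle=1$, such that $(-\nA^2-\mu)\phi+\epsilon^2|\phi|^2\phi=0$. The component of this equation orthogonal to $u$ determines $\phi=u+O(\epsilon^2)$ as a smooth function of $(\epsilon^2,\mu)$. The left-hand side is then a multiple of $u$. Pairing with $\phi$ shows that the coefficient is real and equal to $2\pi-\mu+\alpha_0\epsilon^2+O(\epsilon^4)$. We thus obtain a smooth branch
\begin{equation}\label{e:branch}
 \Phi=\epsilon(u+O(\epsilon^2)),\qquad \mu=2\pi+\alpha_0\epsilon^2+O(\epsilon^4).
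\end{equation}
By uniqueness, $u$ and $\Phi$ have a definite parity under $x\mapsto-x$. By elliptic regularity, $\Phi$ is real analytic.

For a function $\varphi$ on $\R^2$ we define
\begin{equation}\label{e:J}
 J\varphi=i\varphi\,\Phi+\frac1{2\pi}\nabla^\perp\varphi\cdot\nA\Phi .
\end{equation}
For $\varphi=\theta+2\pi h\wedge x$ this is the derivative of $e^{is\theta}T_{sh}\Phi$ at $s=0$. Hence the tangent space to $\Sigma$ at $\Phi$ is
\[
 \TT=\{J\varphi\ |\ \varphi\hbox{ real and affine}\}.
\]
If such a $J\varphi$ vanishes, then $h\cdot\nabla|\Phi|^2=0$, and \eqref{e:fourier}, \eqref{e:branch} force $h=0$ and then $\theta=0$. So the stabilizer of $\Phi$ in $G$ is discrete. It contains the operators $\chi(\ell)T_\ell$, hence $\Sigma$ is a compact three-dimensional manifold covered by $G$. By analyticity, restriction to any disc $B$ embeds $\Sigma$ into $L^2(B)$. In particular, the distances induced on $\Sigma$ by any two Sobolev norms on two fixed discs are equivalent.

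We finally discuss the Cauchy problem. Let
\[
 \mathsf e(\psi)=|\nA\psi|^2-\mu|\psi|^2+\tfrac12|\psi|^4 .
\]
For $\psi=\Phi+v$ with $v\in C_c^\infty$, the integral of $\mathsf e(\psi)-\mathsf e(\Phi)$ equals
\begin{equation}\label{e:H}
 \HH(\psi)=\int\Big(|\nA v|^2+(|\Phi|^2-\mu)|v|^2+\tfrac12\big(2\Re\bar\Phi v+|v|^2\big)^2\Big)dx,
\end{equation}
which defines a smooth function of $v\in H^1_A$. With $\langle f,g\rangle=\Re\int f\bar g$, we have for small $v$
\[
 \HH(\Phi+v)=\langle\LL v,v\rangle+O(\|v\|^3_{H^1_A}),\qquad
 \LL v=(-\nA^2-\mu+2|\Phi|^2)v+\Phi^2\bar v .
\]
Differentiating along $\Sigma$ shows that $\LL$ annihilates $\TT$.

Writing $\psi=e^{-i\mu t}(\Phi+v)$ turns \eqref{e:gp} into $iv_t=-\nA^2v+f(v)$. The map $f$ is locally Lipschitz on $H^2_A$ and satisfies $\|f(v)\|_{H^2_A}\le C(1+\|v\|_\infty^2)\|v\|_{H^2_A}$. So there is a unique local solution in $H^2_A$, and $\HH(\Phi+v)$ is conserved. By \eqref{e:H},
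\[
 \|\nA v\|_2^2+\|v\|_4^4\le C(|\HH|+\|v\|_2^2),\qquad
 \Big|\frac{d}{dt}\|v\|_2^2\Big|\le C(\|v\|_2^2+\|v\|_4^4).
\]
Thus $\|v\|_{H^1_A}$ stays bounded on finite time intervals. The Brezis--Gallouet inequality \cite{BG}, applied on unit discs after a magnetic translation, then gives $\|v\|_\infty^2\le C\log(2+\|v\|_{H^2_A})$ on such intervals. By Gronwall's lemma the solution is global.

\section{Nonlinear stability}\label{s:3}

In this section $\epsilon>0$ is small and fixed, and constants may depend on it.

\subsection{Main estimate and strategy of proof}

For $s=0,1$ we put
\[
 d_s(x)=\inf_{p\in\Sigma}\|\psi-p\|_{H^s_A(B(x,1))},\qquad N_s(\psi)=\|d_s\|_{L^2},
\]
so that $N_0\le N_1=N$. The linear counterpart of $N_0$ is
\[
 d_\lin(x)=\dist_{L^2(B(x,1))}(v,\TT),\qquad N_\lin(v)=\|d_\lin\|_{L^2}.
\]
By Fubini's theorem, $N_s$ is Lipschitz for the $H^s_A$ norm, and $N_\lin$ for the $L^2$ norm. Theorem~\ref{t:1} will follow from the next result.

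\begin{Proposition}\label{p:coer}
There are $c,\delta_1>0$ such that $\HH(\psi)\ge cN(\psi)^2$ for all $\psi\in\Phi+H^1_A$ with $N(\psi)<\delta_1$.
\end{Proposition}

The proof rests on two claims.

\medskip\noindent{\bf Claim 1:} There is $c>0$ such that $\langle\LL v,v\rangle\ge cN_\lin(v)^2$ for all $v\in H^1_A$.

\medskip\noindent{\bf Claim 2:} If $\psi\in\Phi+C_c^\infty$ and $N=N(\psi)$ is small, there is $v\in C_c^\infty$ such that
\begin{equation}\label{e:c2}
 |\HH(\psi)-\langle\LL v,v\rangle|\le CN^3,\qquad N_0(\psi)\le CN_\lin(v)+CN^2 .
\end{equation}
In addition, $\HH(\psi)\ge cN^2-CN_0(\psi)^2$.

\medskip
Neither $\psi-\Phi$ nor $v$ is small in Claim~2, and in general they are not close to each other. Claim~1 is proved in Section~\ref{s:4}.

\subsection{The energy in deformed coordinates}

Let $D,\vartheta,w\in C_c^\infty$, where $D$ is a real vector field with $\|\nabla D\|_\infty\le1/2$, $\vartheta$ is real, and $w$ is complex. We define $\psi$ and a vector field $a$ by
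\begin{equation}\label{e:ansatz}
 \psi\circ X=e^{i\vartheta}(\Phi+w),\qquad X(y)=y+D(y),\qquad a=\nabla\vartheta+A-X^*A,
\end{equation}
where $(X^*A)_j=A(X)\cdot\partial_jX$. With $\varphi=\vartheta-A\cdot D$, a direct calculation gives
\begin{equation}\label{e:a}
 a=\nabla\varphi-2\pi D^\perp-\pi D\wedge\nabla D,\qquad \curl(D\wedge\nabla D)=2\det\nabla D .
\end{equation}
The relevant variables are $Z=(D,a,w)$, which we measure by
\[
 \|Z\|=\|\nabla D\|_2+\|a\|_2+\|w\|_{H^1_A},\qquad |Z|_\infty=\|\nabla D\|_\infty+\|a\|_\infty .
\]
We call a triple $Z\in C_c^\infty$ {\it compatible} if it obeys the linearization of \eqref{e:a}, that is, if $a=\nabla\varphi-2\pi D^\perp$ for some $\varphi\in C_c^\infty$. Equivalently, $\curl a=-2\pi\div D$. To a compatible triple we associate
\begin{equation}\label{e:vZ}
 v_Z=w+i\varphi\Phi-D\cdot\nA\Phi .
\end{equation}

\begin{Lemma}\label{l:Q}
There is a quadratic form $Q$ with the following properties.
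\begin{enumerate}
\item[(i)] $Q$ is bounded for the norm $\|Z\|$, and
\[
 Q(Z)\ge\tfrac12\|\nA w\|_2^2-C(\|\nabla D\|_2^2+\|a\|_2^2+\|w\|_2^2).
\]
\item[(ii)] If $Z$ is compatible, then $Q(Z)=\langle\LL v_Z,v_Z\rangle$.
\item[(iii)] If $\psi$ and $Z$ are related by \eqref{e:ansatz} and $|Z|_\infty+\|Z\|\le1/2$, then
\[
 |\HH(\psi)-Q(Z)|\le C(|Z|_\infty+\|Z\|)\|Z\|^2 .
\]
\end{enumerate}
\end{Lemma}

\begin{Proof}
From \eqref{e:ansatz} we get $(\nA\psi)\circ X=e^{i\vartheta}(\nabla X)^{-T}(\nA+ia)\Psi$, where $\Psi=\Phi+w$. Changing variables, we find $\HH(\psi)=\KK(Z)$ with
\[
 \KK(Z)=\int\Big\{\Big(|(\nabla X)^{-T}(\nA+ia)\Psi|^2-\mu|\Psi|^2+\tfrac12|\Psi|^4\Big)\det\nabla X-\mathsf e(\Phi)\Big\}dy .
\]
The integrand is a polynomial in $a,w,\nA w$ whose coefficients are smooth in $\nabla D$ and bounded in $y$. Let $\KK_1,\KK_2$ be the linear and quadratic parts of $\KK$. The remainder is bounded by
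\[
 C|Z|_\infty\|Z\|^2+C\int(|w|^3+|w|^4)\le C(|Z|_\infty+\|Z\|)\|Z\|^2 .
\]

The dependence of $\KK_1$ on $a$ is through the term $2\int j\cdot a$, where $j=\Im(\bar\Phi\nA\Phi)$. This field is periodic, divergence free and odd. So $j=\nabla^\perp m$ with $m$ periodic, and by \eqref{e:a}
\begin{equation}\label{e:null}
 \KK_1(0,-\pi D\wedge\nabla D,0)=4\pi\int m\det\nabla D .
\end{equation}
We define $Q(Z)=\KK_2(Z)+4\pi\int m\det\nabla D$. Then (i) holds, because the only term quadratic in $\nA w$ is $\int|\nA w|^2$.

Let $Z$ be compatible, and put $\vartheta=\varphi+A\cdot D$. Let $\psi_s$ be given by \eqref{e:ansatz} with data $(sD,s\vartheta,sw)$. Then $\psi_s=\Phi+sv_Z+O(s^2)$, and the corresponding triple is $sZ+s^2(0,-\pi D\wedge\nabla D,0)$. Hence
\[
 s^2\langle\LL v_Z,v_Z\rangle=\HH(\psi_s)+O(s^3)=s\KK_1(Z)+s^2Q(Z)+O(s^3).
\]
This proves (ii), and also shows that $\KK_1$ vanishes on compatible triples.

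Finally, if $Z$ comes from \eqref{e:ansatz}, then $Z+(0,\pi D\wedge\nabla D,0)$ is compatible by \eqref{e:a}. Therefore $\KK_1(Z)$ equals \eqref{e:null}, so that $\KK_1(Z)+\KK_2(Z)=Q(Z)$. This gives (iii).
\end{Proof}

\subsection{Construction of the modulation}

\begin{Lemma}\label{l:mod}
If $\psi\in\Phi+H^1_A$ and $N(\psi)$ is small, then $\psi$ has a representation \eqref{e:ansatz} with $D,\vartheta$ smooth and
\begin{gather}
 |Z|_\infty+\|\nabla D\|_2+\|a\|_2+\|w\|_2\le CN_0,\label{e:m1}\\
 \|\nA w\|_2\le CN,\qquad N\le C(N_0+\|\nA w\|_2).\label{e:m2}
\end{gather}
If $\psi-\Phi\in C_c^\infty$, then $D,\vartheta,w\in C_c^\infty$.
\end{Lemma}

\begin{Proof}
Let $\eta(x)=\|d_0\|_{L^2(B(x,5))}$, so that $\|\eta\|_2+\|\eta\|_\infty\le CN_0$. Let $r(x)$ be the distance from $\psi$ to $\Sigma$ in $L^2(B(x,\frac12))$. Since $r(x)\le d_0(x')$ when $|x'-x|\le\frac12$, we have $r\le C\eta(x_0)$ on $B(x_0,4)$. In particular $r$ is uniformly small.

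Fix a nonzero cut-off $\zeta\in C_c^\infty(B(0,\frac12))$, $\zeta\ge0$, and consider
\[
 F(x,p)=\int\zeta(x'-x)\,|\psi(x')-p(x')|^2\,dx',\qquad p\in\Sigma .
\]
The translation $T_{-x}$ reduces the study of $F(x,\cdot)$ to the case $x=0$, so the following statements are uniform in $x$. As $\Sigma$ is a compact embedded manifold and $r$ is small, $F(x,\cdot)$ has a unique minimizer $p_x$. It is nondegenerate and depends smoothly on $x$. Comparing $p_x$ with the minimizers which define $r$ and $d_s$, and using the equivalence of distances on $\Sigma$, we obtain
\begin{equation}\label{e:px}
 \|\psi-p_x\|_{L^2(B(x,1/2))}\le Cr(x),\qquad \|\psi-p_x\|_{H^s_A(B(x,1))}\le Cd_s(x).
\end{equation}
The derivative $\partial_x$ only acts on $\zeta$, so $\partial_x\partial_pF(x,p_x)=O(r(x))$. Hence $\|\partial_xp_x\|_{L^2(B(x,1/2))}\le Cr(x)$.

Since $\R^2$ is simply connected, there is a smooth lift $g(x)=(\theta(x),h(x))\in G$ with $p_x=g(x)\Phi$, and $|\nabla h|\le Cr$. If $\psi-\Phi$ has compact support, then $p_x=\Phi$ outside a disc, and we choose the lift which is the identity there. Let $X$ be the inverse of the diffeomorphism $x\mapsto x-h(x)$. Put $\vartheta(y)=\theta(x)+\pi h(x)\wedge x$ for $x=X(y)$, and define $w$ and $a$ by \eqref{e:ansatz}.

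The construction is covariant. If $\psi$ is replaced by $g_0\psi$ with $g_0\in G$, then $X$ is shifted by a constant and $\nabla D,a,w$ are unchanged. If in addition $g_0=\chi(\ell)T_\ell$, we may also compose the lift on the right with $g_0^{-1}$, which translates $\nabla D$, $a$ and $w$ by $\ell$. To estimate near a pair of points $y_0$ and $x_0=X(y_0)$, we may therefore assume that $x_0=y_0$ lies in a fixed cell and that $g(x_0)$ is the identity. We call this the {\it normalized frame}. In that frame, integrating the bound on $\partial_xp_x$ gives
\begin{equation}\label{e:frame}
 \|D\|_{C^1(B(y_0,3))}+\|\vartheta\|_{C^1(B(y_0,3))}\le C\eta(x_0).
\end{equation}
Thus $|\nabla D(y_0)|+|a(y_0)|\le C\eta(x_0)$. Moreover
\[
 w=e^{-i\vartheta}(\psi-\Phi)\circ X+(e^{-i\vartheta}\Phi\circ X-\Phi),
\]
and \eqref{e:px}, \eqref{e:frame} yield
\begin{align*}
 \|w\|_{H^s_A(B(y_0,1/2))}&\le C\big(d_s(x_0)+\eta(x_0)\big),\\
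 d_1(x_0)&\le C\big(\|w\|_{H^1_A(B(y_0,2))}+\eta(x_0)\big).
\end{align*}
These inequalities do not depend on the frame. We square them and integrate over $y_0$. As $\det\nabla X$ is close to $1$, we obtain \eqref{e:m1} and \eqref{e:m2}.
\end{Proof}

\subsection{Proof of Claim 2}\label{ss:c2}

Let $Z$ be given by Lemma~\ref{l:mod}. By Lemma~\ref{l:Q}~(iii), $\HH(\psi)=Q(Z)+O(N^3)$. Together with Lemma~\ref{l:Q}~(i) and \eqref{e:m1}, \eqref{e:m2}, this proves the last assertion of the claim.

The triple $Z$ is not compatible, since $\curl a=-2\pi(\div D+\det\nabla D)$. We correct it with Bogovskii's lemma \cite[Section~III.3]{Ga}: if $B$ is a disc and $f\in C_c^\infty(B)$ has zero mean, there is $E\in C_c^\infty(B)$ with $\div E=f$ and $\|\nabla E\|_2\le C\|f\|_2$. By scaling, $C$ does not depend on $B$. We take $f=\det\nabla D$, so that
\[
 \|\nabla E\|_2\le C\|\nabla D\|_\infty\|\nabla D\|_2\le CN^2 .
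\]
The triple $Z'=(D+E,a,w)$ is compatible. Let $\varphi'$ be its potential and put $v=v_{Z'}$. Then $Q(Z)=Q(Z')+O(N^3)$, and Lemma~\ref{l:Q}~(ii) gives the first estimate in \eqref{e:c2}.

For the second one, fix $y_0$ and $x_0=X(y_0)$, and set
\[
 B=B(y_0,1),\qquad \omega(y_0)=\eta(x_0)+\|w\|_{H^1_A(B(y_0,2))}.
\]
Note that $\|\omega\|_2+\|\omega\|_\infty\le CN$. Let $\psi_*,D_*,\varphi_*$ be the values of $\psi,D,\varphi$ in the normalized frame. We apply the lattice translation used in that frame to $Z'$ and $v$ as well, which is harmless because it preserves $\TT$. Expanding \eqref{e:ansatz} with the help of \eqref{e:frame}, we find
\[
 \psi_*=\Phi+v_*+O(\omega^2),\qquad v_*=w+i\varphi_*\Phi-D_*\cdot\nA\Phi=O(\omega),
\]
both in $L^2(B)$. Here we used $\|w\circ X^{-1}-w\|_{L^2(B)}\le C\eta\|\nabla w\|_{L^2(B(y_0,2))}$, valid in that frame. Let $\xi$ be the projection of $v_*$ onto $\TT$ in $L^2(B)$. Since $\xi=O(\omega)$, the function $\Phi+\xi$ is within $O(\omega^2)$ of $\Sigma$. Therefore
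\begin{equation}\label{e:d0}
 d_0(x_0)\le\dist_{L^2(B)}(v_*,\TT)+C\omega^2 .
\end{equation}

It remains to compare $v_*$ with $v$. Let $\bar E$ be the mean of $E$ over $B$. As $D-D_*$ is constant, we have $D+E-D_*=h+(E-\bar E)$ for a constant vector $h$. By \eqref{e:a} and \eqref{e:frame},
\[
 \nabla(\varphi'-\varphi_*)=2\pi h^\perp+2\pi(E-\bar E)^\perp+O(\eta^2)\qquad\hbox{on }B .
\]
By Poincar\'e's inequality there is thus a real constant $\theta$ such that
\[
 \|v-v_*-J(\theta+2\pi h\wedge y)\|_{L^2(B)}\le C\big(\|\nabla E\|_{L^2(B)}+\eta^2\big).
\]
With \eqref{e:d0} we get $d_0(x_0)\le d_\lin(y_0)+C(\omega^2+\|\nabla E\|_{L^2(B)})$. Taking $L^2$ norms in $y_0$ completes the proof.\hfill$\Box$

\subsection{Proof of Proposition~\ref{p:coer} and Theorem~\ref{t:1}}

By density and continuity we may assume that $\psi\in\Phi+C_c^\infty$. Claim~1 and \eqref{e:c2} give $\HH\ge cN_0^2-CN^3$. We add to this a small multiple of $\HH\ge cN^2-CN_0^2$ and obtain $\HH\ge cN^2-CN^3$. This proves the proposition.

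For the solution in Theorem~\ref{t:1}, the function $N(\psi(t))=N(\Phi+v(t))$ is continuous, and it is at most $\sqrt\pi\,\|v_0\|_{H^1_A}$ at $t=0$. As long as it is smaller than $\delta_1$,
\[
 cN(\psi(t))^2\le\HH(\Phi+v(t))=\HH(\Phi+v_0)\le C\|v_0\|_{H^1_A}^2 .
\]
If $\delta_0$ is small, the value $\delta_1$ is therefore never reached, and \eqref{e:main} follows.\hfill$\Box$

\section{Spectrum of the Hessian}\label{s:4}

\subsection{Bloch-wave decomposition and reduced matrix}

For $V=(v,\bar v)$ we have $2\langle\LL v,v\rangle=(\bL V,V)$, where
\[
 \bL=\begin{pmatrix}H&\Phi^2\\ \bar\Phi^2&\bar H\end{pmatrix},\qquad H=-\nA^2-\mu+2|\Phi|^2 .
\]
Let $\Omega$ be the closed Voronoi cell of $\Lambda$ at the origin. The Bloch transform writes $V=\int_\Omega V_k\,dk$ with $V_k\in\BB_k\times\overline{\BB_{-k}}$. It is unitary, and it decomposes $\bL$ into self-adjoint operators $\bL_k$ with compact resolvent. We denote their eigenvalues by $\lambda_1(k)\le\lambda_2(k)\le\dots$. After conjugation by $e_k$, the operators $\bL_k$ act in a fixed space and depend smoothly on $(k,\epsilon)$.

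For $\epsilon=0$, the kernel of $\bL_k$ is spanned by $(u_k,0)$ and $(0,\bar u_{-k})$, and all other eigenvalues are at least $4\pi$. For small $\epsilon$ we thus have $\lambda_3\ge2\pi$ on $\Omega$. We project these two vectors onto the spectral subspace of $\lambda_1,\lambda_2$ and orthonormalize them. In the resulting basis $\bL_k$ is represented by a Hermitian matrix $\epsilon^2M(k,\epsilon)$, with $M$ smooth. By \eqref{e:ab} and \eqref{e:branch},
\begin{equation}\label{e:M}
 M(k,0)=\begin{pmatrix}2\alpha(k)-\alpha_0&\overline{\beta(k)}\\ \beta(k)&2\alpha(k)-\alpha_0\end{pmatrix}.
\end{equation}
The next lemma is the only place where the shape of $\Lambda$ is used. It is proved in the Appendix.

\begin{Lemma}\label{l:theta}
There is $c>0$ such that $\operatorname{tr}M(k,0)>1$ and $\det M(k,0)\ge c|k|^4$ for all $k\in\Omega$.
\end{Lemma}

\begin{Remark}\label{r:sq}
{\rm The linearization of \eqref{e:gp} at $\Phi$ has the Bloch operators $-i\operatorname{diag}(1,-1)\bL_k$. Their two small eigenvalues are $\epsilon^2(\pm\sqrt{-\det M(k,0)}+o(1))$. For the square lattice and $k=(\frac12,0)$, the classical values of the theta constants at $e^{-\pi}$ give $\alpha(k)=2^{-1/4}\alpha_0$ and $\beta(k)=2^{-1/2}\alpha_0$. Since $0<2^{3/4}-1<2^{-1/2}$, the determinant is negative and the small square lattices are unstable. This agrees with the result of \cite{GST} for \eqref{e:lll}.}
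\end{Remark}

\subsection{Spectrum for small $k$}

Lemma~\ref{l:theta} alone does not exclude a negative term of order $\epsilon^2|k|^2$ in $\det M(k,\epsilon)$. We use the symmetries to rule it out. Let $\bJ_k=(Je_k,\overline{Je_{-k}})$, which is the image of $e_k$ under the complexification of $\varphi\mapsto(J\varphi,\overline{J\varphi})$.

\begin{Proposition}\label{p:bloch}
For each small $\epsilon>0$ there are $c,k_0>0$ such that:
\begin{enumerate}
\item[(i)] $\lambda_1(k)\ge c|k|^4$ and $\lambda_2(k)\ge c$ for all $k\in\Omega$;
\item[(ii)] for $|k|\le k_0$, the eigenvalue $\lambda_1(k)$ is simple and has an eigenvector $\mathbf E_k=\bJ_k+O(|k|^2)$.
\end{enumerate}
\end{Proposition}

\begin{Proof}
The operator $\LL J$ is a differential operator in $\varphi$ with coefficients in $\BB_0$, and it annihilates affine functions. It therefore involves only derivatives of order at least two, and
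\begin{equation}\label{e:LJ}
 \bL_k\bJ_k=O(|k|^2).
\end{equation}
In particular $\bJ_0\ne0$ lies in the kernel of $\bL_0$. For small $\epsilon$ we have $\operatorname{tr}M(k,\epsilon)>1$. Hence $\lambda_2\ge\epsilon^2/2$ on $\Omega$, and $\lambda_1(0)=0$ is simple. Let $\mathbf E_k$ be the projection of $\bJ_k$ onto the first eigenspace. By \eqref{e:LJ}, $\bJ_k-\mathbf E_k=O(|k|^2)$, which proves (ii).

For real $\varphi\in C_c^\infty$, the triple $Z=(-\nabla^\perp\varphi/2\pi,0,0)$ is compatible and $v_Z=J\varphi$. Lemma~\ref{l:Q} thus gives
\[
 |\langle\LL J\varphi,J\varphi\rangle|\le C\|\nabla^2\varphi\|_2^2 .
\]
This extends to Schwartz functions. The function $(\bL_k\bJ_k,\bJ_k)$ is continuous and even in $k$. Letting the Fourier transform of $\varphi$ concentrate at $\pm k$, we obtain $(\bL_k\bJ_k,\bJ_k)=O(|k|^4)$. Consequently
\[
 \lambda_1(k)\|\mathbf E_k\|^2=(\bL_k\bJ_k,\bJ_k)-(\bL_k\bJ_k,\bJ_k-\mathbf E_k)=O(|k|^4).
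\]

So, for every small $\epsilon>0$ and by continuity for $\epsilon=0$, the derivatives of $\det M(\cdot,\epsilon)$ of order at most three vanish at $k=0$. Since $\det M$ is smooth in $(k,\epsilon)$, Taylor's formula gives
\[
 |\det M(k,\epsilon)-\det M(k,0)|\le C\epsilon|k|^4,\qquad k\in\Omega,
\]
with $C$ independent of $\epsilon$. Now (i) follows from Lemma~\ref{l:theta}.
\end{Proof}

\subsection{Proof of Claim 1}\label{ss:c1}

For $|k|\le k_0$ we write $V_k=\hat\varphi(k)\mathbf E_k+V_k^\perp$ with $V_k^\perp$ orthogonal to $\mathbf E_k$. For the other $k\in\Omega$ we set $\hat\varphi(k)=0$. Let $R_k=V_k-\hat\varphi(k)\bJ_k$. By Proposition~\ref{p:bloch},
\[
 |k|^4|\hat\varphi(k)|^2+\|R_k\|^2\le C(\bL_kV_k,V_k),\qquad k\in\Omega .
\]
We integrate in $k$, and let $\varphi$ be the real part of $\int\hat\varphi(k)e_k\,dk$. Averaging the first component of $V$ with the conjugate of the second, we obtain
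\[
 v=J\varphi+\rho,\qquad \|\nabla^2\varphi\|_2^2+\|\rho\|_2^2\le C\langle\LL v,v\rangle .
\]
On each disc $B=B(x,1)$, the function $\varphi$ is within $C\|\nabla^2\varphi\|_{L^2(B)}$ of an affine function in $H^1(B)$. Since $\Phi$ and $\nA\Phi$ are bounded,
\[
 d_\lin(x)\le C\|\nabla^2\varphi\|_{L^2(B)}+\|\rho\|_{L^2(B)} .
\]
Claim~1 follows by integration in $x$.\hfill$\Box$

\section{The lowest Landau level equation}\label{s:5}

We now prove Theorem~\ref{t:2}. In the definitions of $\Sigma$, $J$, $\TT$, $N_s$ and $v_Z$ we replace $\Phi$ by $u$. Lemma~\ref{l:mod} and the local estimates of Section~\ref{ss:c2} only use the geometry of $\Sigma$, so they remain valid. What is new is the constraint $\Pi\psi=\psi$.

Let $\db=(\nA)_1+i(\nA)_2$, so that $\db^*\db=-\nA^2-2\pi$. Then $\Pi$ projects onto $\ker\db$, and $\|(1-\Pi)f\|_{H^1_A}\le C\|\db f\|_2$. The space $\Pi L^2$ embeds into $H^1_A\cap L^\infty$. We have $\Pi(|u|^2u)=\alpha_0u$, and the substitution $\psi=e^{-i\alpha_0t}(u+v)$ turns \eqref{e:lll} into an ordinary differential equation for $v\in\Pi L^2$. It conserves
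\[
 \HH_0(u+v)=\int\Big((|u|^2-\alpha_0)|v|^2+\tfrac12\big(2\Re\bar uv+|v|^2\big)^2\Big)dx .
\]
As in Section~\ref{s:2}, $\|v\|_2$ cannot blow up, so solutions are global. It suffices to prove that $\HH_0(\psi)\ge cN(\psi)^2$ for $\psi\in u+\Pi L^2$ with $N(\psi)$ small.

\medskip\noindent{\it The Hessian.} Let $\langle\LL_0v,v\rangle$ be the quadratic part of $\HH_0$. On $\Pi L^2$ its Bloch matrices are exactly $M(k,0)$. These are even in $k$ and $M(0,0)$ annihilates $(i,-i)$. Moreover
\[
 Je_k=ie_k(u-k\cdot\nA u)=iu_k+O(|k|^2),
\]
so that $\bJ_k=(iu_k,-i\bar u_{-k})+O(|k|^2)$. With Lemma~\ref{l:theta}, this gives both statements of Proposition~\ref{p:bloch}. The argument of Section~\ref{ss:c1} then yields
\begin{equation}\label{e:c1l}
 \langle\LL_0v,v\rangle\ge cN_\lin(v)^2,\qquad v\in\Pi L^2 .
\end{equation}

\noindent{\it The energy in deformed coordinates.} The function $|u|^2u-\alpha_0u\in\BB_0$ is orthogonal to $u$. It is therefore equal to $\db^*\nu$ for a smooth $\nu\in\BB_0$, whose parity we can take opposite to that of $u$. We use $\nu$ as a Lagrange multiplier which is carried along by the deformation. For $\psi$ as in \eqref{e:ansatz}, define $\tilde\nu$ and $\CC(Z)$ by
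\[
 \tilde\nu\circ X=e^{i\vartheta}\nu,\qquad
 \CC(Z)=(1,i)\cdot(\nabla X)^{-T}(\nA+ia)(u+w),
\]
so that $(\db\psi)\circ X=e^{i\vartheta}\CC(Z)$. With $\mathsf e_0(\psi)=\frac12|\psi|^4-\alpha_0|\psi|^2$, put
\[
 \KK(Z)=\int\Big\{\big(\mathsf e_0(u+w)-2\Re\,\bar\nu\,\CC(Z)\big)\det\nabla X-\mathsf e_0(u)\Big\}dy .
\]
We have $\int(\mathsf e_0(\psi)-\mathsf e_0(u))=\HH_0(\psi)+2\langle\db\psi,\nu\rangle$. A change of variables then gives
\begin{equation}\label{e:K0}
 \KK(Z)=\HH_0(\psi)+2\langle\db\psi,\nu-\tilde\nu\rangle .
\end{equation}

We repeat the proof of Lemma~\ref{l:Q} for this $\KK$. Along the curves $\psi_s$ the right-hand side of \eqref{e:K0} is $O(s^2)$, so $\KK_1$ vanishes on compatible triples. The coefficient $2j$ of $a$ in $\KK_1$ is periodic and odd, and it is divergence free because $\KK_1(0,\nabla\varphi,0)=0$. We obtain a bounded form $Q$ such that (iii) holds with $\KK(Z)$ in place of $\HH(\psi)$. Statement (ii) becomes
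\begin{equation}\label{e:Q0}
 Q(Z)=\langle\LL_0v_Z,v_Z\rangle-2\langle\db v_Z,\ i\varphi\nu-D\cdot\nA\nu\rangle .
\end{equation}
For compatible $Z$ we also have $\db v_Z=\CC_1(Z)$, where $\CC_1$ is the linear part of $\CC$. By continuity, \eqref{e:Q0} extends to all $w\in H^1_A$.

\medskip\noindent{\it Conclusion.} Let $\psi=u+v_1$ with $v_1\in\Pi L^2$ and $N(\psi)$ small. Let $\psi^R=u+\zeta(\cdot/R)v_1$, where $\zeta\in C_c^\infty$ equals $1$ near the origin. As $R\to\infty$, we have $\psi^R-\psi\to0$ in $H^1_A$ and $\db\psi^R\to0$ in $L^2$. Below, $o(1)$ refers to this limit. We apply Lemma~\ref{l:mod} to $\psi^R$.

Observe that $\tilde\nu(x)=(g(x)\nu)(x)$. The stabilizer of $u$ acts trivially on $\BB_0$, so $gu\mapsto g\nu$ is a well-defined smooth map on $\Sigma$. Hence
\[
 |\tilde\nu(x)-\nu(x)|\le C\|p_x-u\|_{L^2(B(x,1))}\le C\|\psi^R-u\|_{L^2(B(x,1))},
\]
and $\tilde\nu-\nu$ stays bounded in $L^2$. With $Z'$ and $v=v_{Z'}$ as in Section~\ref{ss:c2}, identity \eqref{e:K0} gives
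\[
 \HH_0(\psi)=Q(Z')+O(N^3)+o(1).
\]
Next, $\|\CC(Z)\|_2=o(1)$ and $\|\CC(Z)-\CC_1(Z')\|_2\le CN^2$. Thus
\begin{equation}\label{e:dbv}
 \|\db v\|_2=\|\CC_1(Z')\|_2\le CN^2+o(1).
\end{equation}
We replace $w$ by $w-(1-\Pi)v$ in $Z'$. This turns $v$ into $\Pi v$ and changes $Q(Z')$ by $O(N^3)+o(1)$. It also removes the last term in \eqref{e:Q0}. By \eqref{e:c1l}, \eqref{e:dbv} and the second estimate in \eqref{e:c2},
\[
 \HH_0(\psi)\ge cN_\lin(\Pi v)^2-CN^3-o(1)\ge cN_0^2-CN^3-o(1).
\]
Finally, $\CC_1(Z')=\db w+O(|\nabla D|+|\nabla E|+|a|)$ and $\|\nA w\|_2^2=\|\db w\|_2^2+2\pi\|w\|_2^2$. So \eqref{e:m1}, \eqref{e:m2} and \eqref{e:dbv} give $N\le CN_0+CN^2+o(1)$. Letting $R\to\infty$, we conclude that $\HH_0(\psi)\ge cN(\psi)^2$. Theorem~\ref{t:2} now follows by the same continuity argument as Theorem~\ref{t:1}.\hfill$\Box$

\section*{Appendix: Determinant of $M(k,0)$}
\setcounter{equation}{0}
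\renewcommand{\theequation}{A.\arabic{equation}}

We prove Lemma~\ref{l:theta}. The idea is to write the determinant as a sum of terms which all vanish to fourth order at $k=0$. Put
\[
 s_\ell=1-\cos(2\pi\,\ell\wedge k),\qquad
 \delta=\sum_{\ell}e^{-\pi|\ell|^2}s_\ell,\qquad
 U=-\sum_\ell\chi(\ell)e^{-\pi|\ell|^2/2}s_\ell ,
\]
where the sums run over $\Lambda$. By Poisson's formula, $\alpha(k)=\sum_\ell e^{-\pi|\ell|^2}e^{2\pi i\,\ell\wedge k}=\alpha_0-\delta$. We claim that
\begin{equation}\label{e:det}
 \det M(k,0)=\frac12U^2+4\delta^2-2\alpha_0\sum_\ell e^{-\pi|\ell|^2}s_\ell^2 .
\end{equation}

For each of the four classes $\gamma\in\Lambda/2\Lambda$, define the real number
\[
 f_\gamma=\sum_{m\in\gamma}e^{-\pi|m|^2/2}e^{2\pi i\,m\wedge k}.
\]
Poisson's formula gives
\begin{equation}\label{e:poisson}
 \sum_{p\in\gamma}e^{-\pi|p+2k|^2/2}=\frac12\sum_{\gamma'}(-1)^{\gamma\wedge\gamma'}f_{\gamma'} .
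\end{equation}
We label the classes $0,1,2,3$, with $0=2\Lambda$. For $k=0$ and $\gamma=0$, \eqref{e:poisson} says that $f_0=f_1+f_2+f_3$. For general $k$ it follows that $U=f_0-f_1-f_2-f_3$.

In the double sum for $|\beta(k)|^2$, we pass from $\ell,\ell'$ to $m=\ell'-\ell$ and $p=\ell+\ell'$, which lie in the same class. Using \eqref{e:poisson} we find
\[
 |\beta(k)|^2=\frac12\sum_{\gamma,\gamma'}(-1)^{\gamma\wedge\gamma'}f_\gamma f_{\gamma'}=\sum_\gamma f_\gamma^2-\frac12U^2 .
\]
The inverse change of variables gives $\sum_\gamma f_\gamma^2=\alpha_0\,\alpha(2k)$. Since $1-\cos2x=4s-2s^2$ for $s=1-\cos x$, we have
\[
 \alpha(2k)=\alpha_0-4\delta+2\sum_\ell e^{-\pi|\ell|^2}s_\ell^2 .
\]
Inserting these formulas into $\det M(k,0)=(\alpha_0-2\delta)^2-|\beta(k)|^2$ proves \eqref{e:det}.

We now use the hexagonal symmetry. Let $\ell_1,\ell_2$ be shortest vectors of $\Lambda$ at angle $\pi/3$, and
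\[
 q=e^{-\pi|\ell_1|^2}=e^{-2\pi/\sqrt3}=0.0265799\ldots
\]
Then $\alpha_0=1+6q+6q^3+6q^4+\dots<1.1596$. As $\alpha(k)\ge2-\alpha_0$, we get $\operatorname{tr}M(k,0)\ge8-6\alpha_0>1$.

Rotation by $\pi/3$ splits $\Lambda\setminus\{0\}$ into orbits of six points. Each orbit has one representative $\ell=i\ell_1+j\ell_2$ with integers $i\ge1$, $j\ge0$, and $e^{-\pi|\ell|^2}=q^{i^2+ij+j^2}$. There are $n$ orbits with $i+j=n$, and they satisfy $i^2+ij+j^2\ge3n^2/4$. Let $\mathsf R$ be the rotation by $2\pi/3$, and put
\[
 \sigma_\ell=s_\ell+s_{\mathsf R\ell}+s_{\mathsf R^2\ell},\qquad \sigma=\sigma_{\ell_1}=\sigma_{\ell_2}.
\]
The function $\ell\mapsto\sqrt{2s_\ell}=|1-e^{2\pi i\,\ell\wedge k}|$ is subadditive, which has two consequences. First, $\sigma_\ell\le(i+j)^2\sigma$ by Minkowski's inequality. Second, since $\ell+\mathsf R\ell+\mathsf R^2\ell=0$, the square roots of the three terms of $\sigma_\ell$ are the sides of a triangle. Heron's formula then gives $s_\ell^2+s_{\mathsf R\ell}^2+s_{\mathsf R^2\ell}^2\le\frac12\sigma_\ell^2$.

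Over the orbit of $\ell$, the sum of $s$ is thus $2\sigma_\ell$ and the sum of $s^2$ is at most $\sigma_\ell^2$. Using also $s_{2\ell}\le4s_\ell$ for the negative terms of $U$, we obtain
\begin{align*}
 \delta&\ge2q\,\sigma\ge0.05315\,\sigma,\\
 U&\ge\Big(2q^{1/2}-8q^2-8\sum_{n\ge2}n^3q^{3n^2/2}\Big)\sigma\ge0.3204\,\sigma,\\
 \sum_\ell e^{-\pi|\ell|^2}s_\ell^2&\le\Big(q+16q^3+16q^4+\sum_{n\ge3}n^5q^{3n^2/4}\Big)\sigma^2\le0.02689\,\sigma^2 .
\end{align*}
Both series in $n$ are smaller than $10^{-8}$. By \eqref{e:det},
\[
 \det M(k,0)\ge(0.05132+0.01129-0.06237)\,\sigma^2\ge2\cdot10^{-4}\,\sigma^2 .
\]
Finally, $\sigma$ vanishes only for $k\in\Lambda$, and its minimum at $k=0$ is nondegenerate. Hence $\sigma\ge c|k|^2$ on $\Omega$, and the lemma is proved.\hfill$\Box$

\end{document}
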